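\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\D}{\mathbb{D}^{1,2}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Spectral Criteria for Free Energy Fluctuations and Their Application to the Imry--Ma Phenomenon under Hyperuniform Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the planar random-field Ising model has a unique Gibbs state, at every temperature including zero, for every stationary Gaussian field whose spectral measure is not purely singular. The spectral measure may vanish to any order at the origin, or on a whole neighborhood of it. For such hyperuniform fields the Imry--Ma estimate predicts that order survives weak disorder, and the theorem shows that it does not. We also extend both parts of the Aizenman--Wehr theorem, for general spin systems in dimension $d\le2$ and for $O(n)$ models in dimension $d\le4$, to hyperuniform Gaussian fields whose spectral density is regular and positive almost everywhere. The proofs write the variance of a free energy difference as a sum of non-negative spectral terms, one for each Wiener chaos. Hyperuniformity cancels the first term, and we show that the terms cannot all cancel.
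\end{abstract}

\tableofcontents

\section{Introduction and main results}
\subsection{A general framework}

Let $h=(h_x)_{x\in\Z^d}$ be a centered stationary Gaussian field, and let
\[\mu=S(\xi)\dd\xi+\mu_s\]
be the Lebesgue decomposition of its spectral measure on $\T^d=\R^d/\Z^d$. We regard $h$ as the quenched disorder of a spin system, and we study the difference $G_L$ between the free energies of two competing phases in the box $\Lambda_L=\{-L,\dots,L\}^d$. This difference is limited by the cost of an interface, of order $L^{d-1}$, or by the cost $L^{d-2}$ of a spin wave when there is a continuous symmetry. Imry and Ma \cite{IM75} approximated $G_L$ by a multiple of $\sum_{x\in\Lambda_L}h_x$. For independent variables this sum has order $L^{d/2}$, which suggests that phase coexistence is destroyed for $d\le2$ in general, and for $d\le4$ under a continuous symmetry. Aizenman and Wehr \cite{AW90} proved both statements.

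The field is called \emph{hyperuniform} if this sum has variance $o(L^d)$, and \emph{stealthy} if $\mu$ vanishes near the origin. For a discrete derivative of an i.i.d.\ field, for instance, the sum has order $L^{(d-1)/2}$, and the same comparison predicts that coexistence survives in the plane. Replacing $L^{d/2}$ by the actual fluctuations of the disorder is the usual way to adapt the criterion to correlated fields \cite{Nat83}. It led in \cite{BV14} to the prediction that first-order transitions survive the anticorrelated disorder of random lattices in every dimension $d>1$. The opposite scenario, in which the nonlinearity of the system regenerates the missing long wavelengths, was put forward on physical grounds in \cite{SVSN93}. We know of no rigorous result in the literature that decides between the two for hyperuniform Gaussian fields. Our aim is to decide it.

The approach comes from the work of Gass \cite{Gas25} on local functionals of Gaussian fields. There, the variance of each chaotic component is an integral against a non-negative spectral measure. When one component cancels for a spectral reason, a lower bound is obtained from a later one. The Imry--Ma sum plays the role of the first chaos of $G_L$, and hyperuniformity is a cancellation of this kind. A free energy is not local, however, and its chaotic coefficients cannot be computed. We therefore determine what the cancellation of all components would imply, and rule it out.

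We write $|x|$ for the sup norm on $\Z^d$, and we set $\hat g(\xi)=\sum_xg(x)e^{-2i\pi\xi\cdot x}$ and $\check g(x)=g(-x)$. The spectral measure $\rho_X$ of a stationary square-integrable field $X$, not necessarily centered, is defined by $\E[X_0\cdot X_x]=\int e^{2i\pi\xi\cdot x}\dd\rho_X$. When $h$ takes values in $\R^n$, its components are independent and each has spectral measure $\mu$. For any real $g\in\ell^2(\Z^d)$ with $|\hat g|^2\le S$, we can realize the field as
\begin{equation}\label{eq:dec}
h=g*W+\zeta,
\end{equation}
where the $W_y$ are i.i.d.\ standard Gaussian vectors of $\R^n$, and $\zeta$ is an independent stationary Gaussian field with spectral measure $\mu-|\hat g|^2\dd\xi$.

Let $\FF=\sigma(W,\zeta)$. We denote by $\pi_q$ the projection onto the $q$-th Wiener chaos of $W$, with $\zeta$ frozen, so that $\pi_0=\E[\,\cdot\,|\zeta]$. We write $\partial_y$ for the gradient in $W_y$, and $\D$ for the Sobolev space of $G\in L^2(\FF)$ with $\sum_y\E|\partial_yG|^2<\infty$. A field $M$ is \emph{covariant} if $M_0\in L^2(\FF)$ and $M_y=M_0\circ\theta_y$, where $\theta_y$ is the shift.

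\subsubsection{The variance as a sum over chaoses}

\begin{theorem}\label{thm:var}
Let $M$ be a covariant field with values in $\R^n$, and let $G_L\in\D$ satisfy
\begin{equation}\label{eq:grad}
\sum_{y\in\Z^d}\E\left|\partial_yG_L-\one_{\Lambda_L}(y)M_y\right|^2=o(L^d).
\end{equation}
Set $X_L=|\Lambda_L|^{-1/2}(G_L-\pi_0G_L)$. Then $X_L$ converges in law to $sZ$, where $Z$ is standard Gaussian, $s\ge0$ is independent of $Z$, and
\[\E[s^2]=\lim_{L\to\infty}\E[X_L^2]=\sum_{q\ge0}\frac{\E|\pi_qM_0|^2}{q+1}.\]
In particular, if $\Pp(|X_L|>C)\to0$ for some constant $C$, then $M=0$ a.s.
\end{theorem}

In the applications $M=\check g*m$, where $m_x$ is the difference between the local order parameters of the two phases. For $g\in\ell^1$ the limiting variance is then
\begin{equation}\label{eq:spec}
\sum_{q\ge0}\frac1{q+1}\int_{\T^d}|\hat g|^2\dd\rho_{\pi_qm}.
\end{equation}
This is the counterpart of the variance formula of \cite{Gas25}. The term of index $q$ comes from the chaos of order $q+1$ of $G_L$. If $\zeta=0$, the first term is $|\hat g(0)|^2|\E m_0|^2$, which is the Imry--Ma estimate.

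Playing a central limit theorem against a deterministic bound is the strategy of \cite{AW90}. Variance bounds that detect a local difference between two states, and not only an averaged one, were obtained for spin glasses in \cite{ANSW14}. Our proof is an application of the Malliavin--Stein method \cite{NP12}.

\subsubsection{An obstruction to total cancellation}

The sum \eqref{eq:spec} vanishes exactly when $\rho_m$ puts no mass on $\{\hat g\neq0\}$. If this set is small, many bounded functionals of $W$ have that property. Finite-valued fields are much more constrained.

\begin{theorem}\label{thm:ent}
Let $(\tau,W)$ be jointly stationary on $\Z^2$, with $W$ i.i.d.\ and $\tau$ taking finitely many real values. If $\rho_\tau(A)=0$ for some set $A$ of positive Lebesgue measure, then $\tau_0$ is independent of $W$.
\end{theorem}

This combines two classical facts: the prediction theorem of Helson and Lowdenslager \cite{HL58}, and the disjointness of zero-entropy systems from i.i.d.\ ones \cite{Fur67}. For the rigidity of finite-valued processes with a spectral gap on $\Z$, see \cite{BSW18}. We will apply it to the difference of two suitably coupled spin configurations.

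\subsection{The random-field Ising model}\label{sec:rfim}

Let $d=2$, $n=1$ and $b\in\R$. Spins $\sigma_x\in\{-1,1\}$ interact through the formal Hamiltonian
\[H(\sigma)=-\sum_{x\sim y}\sigma_x\sigma_y-\sum_x(b+h_x)\sigma_x\]
at temperature $T\ge0$. At $T=0$, a Gibbs state means a configuration whose energy cannot be lowered by flipping finitely many spins.

For i.i.d.\ Gaussian fields, uniqueness of the Gibbs state is due to \cite{AW90}. The influence of the boundary condition was later shown to decay polynomially \cite{AP19}, and then exponentially \cite{DX21,AHP20}. These proofs use the response of the system to a uniform shift of the field in a box. When $\mu$ has a gap at the origin, the law of the disorder gives no access to such a shift at the required cost.

\begin{theorem}\label{thm:ising}
Assume that $\mu$ is not purely singular. Then for every $b\in\R$ and every $T\ge0$, the random-field Ising model on $\Z^2$ has almost surely a unique Gibbs state.
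\end{theorem}

There is no condition on the strength of the disorder, on the decay of its correlations, or on the location of its spectrum. The following heuristic, which is not used in the proof, indicates where the fluctuations come from when $b=0$. In that case $G_L$ is odd in $h$, so only odd chaoses occur.

\medskip\noindent\underline{-- If $S$ is positive at the origin:} the first chaos has variance of order $L^2$, as for independent fields.

\medskip\noindent\underline{-- If $S$ vanishes only at the origin:} the first chaos is negligible. A local cubic term, however, has a variance per site proportional to $\mu^{*3}(0)$, which is positive.

\medskip\noindent\underline{-- If $\mu$ is carried by a small ball around $(\frac12,\frac12)$:} then $\mu^{*q}$ vanishes near the origin for all odd $q$ up to a threshold, which tends to infinity as the ball shrinks. No chaos of fixed order can handle all such fields.

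\medskip
Some assumption on $\mu$ is needed. For $h_x=(-1)^{x_1+x_2}Z$, the sum of $h$ over a finite set is at most $|Z|/4$ times the number of its boundary edges. Both constant configurations are therefore ground states when $b=0$ and $|Z|<4$. We do not settle the case of singular continuous spectra, which includes monochromatic random waves, and we obtain no rate of decay.

\subsection{General spin systems in dimension at most two}\label{sec:gen}

Let the spins take values in a probability space with measure $\kappa$. Let $V$ and $f$ be bounded measurable functions of the spins in $\Lambda_r$, with values in $\R$ and $\R^n$ respectively, and let $V_x,f_x$ be their translates. For $b\in\R^n$ and a finite set $\Lambda$, put
\[H_\Lambda=\sum_{x:\,x+\Lambda_r\subset\Lambda}\big(V_x-(b+h_x)\cdot f_x\big),\qquad F_\Lambda(h,b)=T\log\int e^{-H_\Lambda/T}\dd\kappa^{\otimes\Lambda}.\]
At $T=0$, the expression $T\log\int e^{\,\cdot\,/T}$ is read as an essential supremum. By the usual decomposition into blocks, the limit
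\[p(b)=\lim_{N\to\infty}|\Lambda_N|^{-1}\,\E F_{\Lambda_N}(h,b)\]
exists and is convex. A first-order transition, that is, a jump in the density of $f$, is a point where $p$ is not differentiable. This setting contains random-field and random-bond Potts models as well as spin glasses. For independent disorder the next theorem is due to \cite{AW90}, and it was made quantitative in \cite{DHP24}.

\begin{theorem}\label{thm:gen}
Let $d\le2$. Assume that $S$ is bounded below by a continuous function that is positive almost everywhere. Then for every $T\ge0$, the function $p$ is differentiable on $\R^n$.
\end{theorem}

Thus $S$ may vanish at the origin to any order, even an infinite one. Unlike Theorem \ref{thm:ising}, this result does not allow a spectral gap. Our treatment of gaps relies on the monotonicity of the Ising model.

\subsection{Continuous symmetry in dimension at most four}

The $O(n)$ model, for $n\ge2$, is the case where $\kappa$ is uniform on the unit sphere of $\R^n$, $V=-\sum_{i=1}^d\sigma_0\cdot\sigma_{e_i}$ and $f=\sigma_0$. If $S(\xi)\asymp|\xi|^a$ near the origin, the Imry--Ma estimate compares $L^{(d-a)/2}$ with $L^{d-2}$. It predicts that the magnetization survives when $d>\max(2,4-a)$.

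\begin{theorem}\label{thm:on}
Let $d\le4$ and $h=g*W$, where $\hat g\ne0$ almost everywhere and
\begin{equation}\label{eq:decay}
|g(x)|\le C(1+|x|)^{-d-\delta}\quad\text{for some }\delta>0.
\end{equation}
Then for every $T\ge0$, the function $p$ of the $O(n)$ model is differentiable at $b=0$. In other words, there is no spontaneous magnetization.
\end{theorem}

The theorem applies to every nonzero finitely supported kernel. It also applies to the fractional Laplacians $\hat g(\xi)=(\sum_i\sin^2\pi\xi_i)^{a/4}$, for which $S(\xi)\asymp|\xi|^a$ with any $a>0$.

\section{Wiener chaos and spectral measures}
\subsection{Gaussian identities}

The operator $\RR=\sum_q(q+1)^{-1}\pi_q$ is a contraction of $L^2(\FF)$ that commutes with the shifts. Let $X\in\D$ with $\pi_0X=0$, and let $\varphi$ be $C^1$ with bounded derivative. The integration by parts formula \cite[Section 2.9]{NP12}, applied with $\zeta$ frozen, states that
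\begin{equation}\label{eq:ibp}
\E[X\varphi(X)\,|\,\zeta]=\E\Big[\varphi'(X)\sum_y\partial_yX\cdot\RR\,\partial_yX\,\Big|\,\zeta\Big].
\end{equation}
For a finitely supported $w$, the law of $W+w$ has a density of $L^2$ norm $e^{\|w\|_2^2/2}$ with respect to the law of $W$. Hence, for $U\in L^2(\FF)$,
\begin{equation}\label{eq:cm}
\E|U(W+w,\zeta)|\le e^{\|w\|_2^2/2}\,\|U\|_{L^2}.
\end{equation}

\subsection{Absolute continuity and prediction}

\begin{lemma}\label{lem:ac}
(i) If a covariant field $m$ is a function of $W$ alone, then the spectral measure of $m-\E m_0$ is absolutely continuous.

(ii) If $g\ne0$, every finite-dimensional marginal of $g*W$ is non-degenerate.
\end{lemma}
\begin{proof}
For (i) we may assume that $m$ is real. The non-constant products of normalized Hermite polynomials in the coordinates of $W$ form an orthonormal basis of the centered square-integrable functions of $W$. The shifts permute this basis freely. Choose one element $P_j$ in each orbit and write $m_0-\E m_0=\sum_{j,x}c_j(x)\,P_j\circ\theta_x$. The spectral measure is then $\sum_j|\hat c_j|^2\dd\xi$.

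For (ii), each component of $\sum_xa_x(g*W)_x$ has variance $\int|\hat a|^2|\hat g|^2\dd\xi$. This is positive because a nonzero trigonometric polynomial vanishes only on a null set.
\end{proof}

Let $\prec$ be the lexicographic order on $\Z^2$, and let $\rho$ be a finite positive measure on $\T^2$ whose absolutely continuous part has density $u$. The theorem of Helson and Lowdenslager \cite[Theorem 1]{HL58} states that
\begin{equation}\label{eq:hl}
\inf\int\Big|1+\sum_{x\prec0}a_xe^{2i\pi\xi\cdot x}\Big|^2\dd\rho=\exp\int\log u\dd\xi.
\end{equation}
The infimum is over finite sums, and the right-hand side is zero if $\log u$ is not integrable.

\section{Filtered spin fields of the Ising model}\label{sec:filter}

Throughout this section we work in the setting of Theorem \ref{thm:ising}.

\subsection{Extremal states and choice of the filter}

Let $\nu_\Lambda^\pm$ be the Gibbs measures in a box $\Lambda$ with constant boundary conditions $\pm1$, and let $F_\Lambda^\pm$ be $T$ times the logarithms of their partition functions. At $T=0$, $F_\Lambda^\pm$ is the maximum of minus the energy, and $\nu_\Lambda^\pm$ is the Dirac mass at the maximizer. The maximizer is a.s.\ unique, since the restriction of $h$ to $\Lambda$ has a density.

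We use the standard consequences of monotonicity, see \cite[Chapter 7]{Bov06}. As $\Lambda$ increases to $\Z^2$, the measures $\nu_\Lambda^+$ decrease stochastically to a Gibbs state $\nu^+$, and the measures $\nu_\Lambda^-$ increase to a Gibbs state $\nu^-$. These states depend covariantly on $h$, and every Gibbs state lies between them.

Let $\sigma^\pm$ be samples of $\nu^\pm$. They are stationary under the joint law of the field and the spins. Put $\rho=\rho_{\sigma^+}+\rho_{\sigma^-}$. For some $\lambda>0$, the set $\{S\ge\lambda^2\}$ has positive measure. Remove from it a symmetric null set carrying the singular part of $\rho$, and choose in what remains a compact symmetric set $A$ of positive measure. Define the real even kernel $g\in\ell^2$ by
\[\hat g=\lambda\one_A,\]
and realize $h$ as in \eqref{eq:dec}, with $\sigma^\pm$ having conditional law $\nu^\pm$ given $\FF$. Convolution by $g$ has norm $\lambda$ on $\ell^2$.

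Choose real, even, finitely supported kernels $g_j$ with $\hat g_j\to\hat g$ in $L^2(\rho)$. The \emph{filtered fields} are the $L^2$ limits
\[\phi^\pm_y=\lim_{j\to\infty}(g_j*\sigma^\pm)_y.\]
Given $\FF$, let $\sigma^{\pm,\Lambda}$ be samples of $\nu_\Lambda^\pm$, coupled with $\sigma^\pm$ so that $\sigma^{+,\Lambda}\ge\sigma^+$ and $\sigma^{-,\Lambda}\le\sigma^-$ in $\Lambda$. Put $\phi^{\pm,\Lambda}=g*(\one_\Lambda\sigma^{\pm,\Lambda})$. The function $F_\Lambda^\pm$ is Lipschitz in the non-degenerate Gaussian vector $(g*W)|_\Lambda$. It therefore belongs to $\D$, and
\begin{equation}\label{eq:dF}
\partial_yF_\Lambda^\pm=\E[\phi_y^{\pm,\Lambda}\,|\,\FF],\qquad\sum_y|\partial_yF_\Lambda^\pm|^2\le\lambda^2|\Lambda|.
\end{equation}

\begin{lemma}\label{lem:loc}
As $L\to\infty$,
\[\sum_{y\in\Z^2}\E\big|\phi_y^{\pm,\Lambda_L}-\one_{\Lambda_L}(y)\phi_y^\pm\big|^2=o(L^2).\]
\end{lemma}
\begin{proof}
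We treat the sign $+$ and write $\Lambda=\Lambda_L$. If $x+\Lambda_R\subset\Lambda$, monotonicity gives
\[\E|\sigma_x^{+,\Lambda}-\sigma_x^+|^2=2\,\E[\sigma_x^{+,\Lambda}-\sigma_x^+]\le2\,\E[\sigma_0^{+,\Lambda_R}-\sigma_0^+],\]
which tends to $0$ as $R\to\infty$. Since convolution by $g$ is bounded on $\ell^2$, we may replace $\phi^{+,\Lambda}$ by $g*(\one_\Lambda\sigma^+)$.

Fix $j$ and let $\chi=|\hat g-\hat g_j|^2$. The fields $g_j*(\one_\Lambda\sigma^+)$ and $\one_\Lambda(g_j*\sigma^+)$ are bounded and differ at only $O(L)$ sites. Also, $\E|\phi_y^+-(g_j*\sigma^+)_y|^2\le\int\chi\dd\rho$. Finally, if $K_L=|\hat\one_\Lambda|^2/|\Lambda|$ denotes the Fej\'er kernel, Plancherel's formula gives
\[\frac1{|\Lambda|}\sum_y\E\big|\big((g-g_j)*(\one_\Lambda\sigma^+)\big)_y\big|^2\le\int\chi\,(K_L*\rho)\dd\xi.\]
The right-hand side tends to $\int\chi\dd\rho$. For the absolutely continuous part of $\rho$, this follows from the $L^1$ convergence of Fej\'er means, since $\chi$ is bounded. For the singular part, we move $K_L$ onto $\chi$. The function $\chi$ is continuous outside the compact set $A$, so $K_L*\chi\to\chi$ there, and dominated convergence applies because the singular part does not charge $A$.

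After division by $|\Lambda|$, the sum in the lemma thus has limit superior at most $C\int\chi\dd\rho$. We conclude by letting $j\to\infty$.
\end{proof}

\subsection{From cancellation to equality in law}

Let $G_L=F^+_{\Lambda_L}-F^-_{\Lambda_L}$. Shifting $W$ tilts the Gibbs measure by an exponential of the filtered field. For this reason, the cancellation of the gradient of $G_L$ controls the whole law of that field.

\begin{lemma}\label{lem:law}
Let $T>0$, and assume that $\sum_y\E|\partial_yG_L|^2=o(L^2)$. Then $\phi^+$ and $\phi^-$ have the same conditional law given $\FF$.
\end{lemma}
\begin{proof}
Fix a finitely supported $w$, and put
\[Y^\pm=\frac1T\sum_yw_y\phi_y^\pm,\qquad Y_\Lambda^\pm=\frac1T\sum_yw_y\phi_y^{\pm,\Lambda},\qquad\Psi_\Lambda^\pm(w)=T\log\E[e^{Y_\Lambda^\pm}\,|\,\FF].\]
Viewing $F_\Lambda^\pm$ as a function of $W$, we have
\[\Psi_\Lambda^\pm(w)=F_\Lambda^\pm(W+w)-F_\Lambda^\pm(W)=\int_0^1\sum_yw_y\,\partial_yF_\Lambda^\pm(W+tw)\dd t.\]
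By \eqref{eq:cm},
\[\E|\Psi_\Lambda^\pm(w)|\le e^{\|w\|_2^2/2}\sum_y|w_y|\,\|\partial_yF_\Lambda^\pm\|_{L^2}.\]
The same bound holds for $\Psi_\Lambda^+-\Psi_\Lambda^-$, with $F_\Lambda^+-F_\Lambda^-$ on the right.

Now average over the boxes $\Lambda=\Lambda_L-v$ with $v\in\Lambda_L$, and use stationarity. By \eqref{eq:dF}, the average of $\E|\Psi_\Lambda^\pm(2w)|$ is bounded in $L$. By assumption, the average of $\E|\Psi_\Lambda^+(w)-\Psi_\Lambda^-(w)|$ tends to zero. By Lemma \ref{lem:loc}, so does the average of $\E|Y_\Lambda^\pm-Y^\pm|$. Markov's inequality then provides a sequence of boxes along which, for both signs,
\begin{equation}\label{eq:three}
\E|\Psi_\Lambda^\pm(2w)|\le C,\qquad\E|\Psi_\Lambda^+(w)-\Psi_\Lambda^-(w)|\to0,\qquad\E|Y_\Lambda^\pm-Y^\pm|\to0.
\end{equation}

We omit the sign in this paragraph. For every $K$, the third property shows that $\E[e^{Y_\Lambda\wedge K}|\FF]\to\E[e^{Y\wedge K}|\FF]$ in $L^1$. Moreover,
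\[0\le\E[e^{Y_\Lambda}|\FF]-\E[e^{Y_\Lambda\wedge K}|\FF]\le e^{-K}\,\E[e^{2Y_\Lambda}|\FF],\]
and the variables $\E[e^{2Y_\Lambda}|\FF]$ are tight by the first property. Letting $K\to\infty$, we find that $\E[e^Y|\FF]$ is a.s.\ finite and is the limit in probability of $\E[e^{Y_\Lambda}|\FF]$.

The second property in \eqref{eq:three} now gives $\E[e^{Y^+}|\FF]=\E[e^{Y^-}|\FF]<\infty$. Almost surely, this holds for all rational finitely supported $w$ at once. The conditional Laplace transforms of the finite-dimensional marginals are then finite everywhere by convexity, hence continuous, hence equal. They determine the laws.
\end{proof}

\section{Free energies of general spin systems}\label{sec:free}

We now use the notation of Section \ref{sec:gen}. We assume that \eqref{eq:dec} holds with a nonzero kernel $g$ satisfying \eqref{eq:decay}. Superscripts denote components in $\R^n$. The function $F_\Lambda$ is convex in the variables $b+h_x$ and $\|f\|_\infty$-Lipschitz in each of them. By Lemma \ref{lem:ac}(ii), it is a.s.\ differentiable at $h$, even when $T=0$. For a fixed $b$ and $0<\eps\le1$, let
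\[D_{\Lambda,\eps}=F_\Lambda(h,b+\eps e_1)-F_\Lambda(h,b-\eps e_1).\]

Write $h=h^{\rm in}+h^{\rm out}$, where $h^{\rm in}=g*(\one_{\Lambda_L}W)$, so that $h^{\rm out}$ is independent of $W|_{\Lambda_L}$. Let
\[\EE_L=\sum_{|x|>3L/2}|h_x^{\rm in}|.\]
For $|x|>3L/2$ and $y\in\Lambda_L$ we have $|x-y|\ge|x|/3$. Hence $\E|h_x^{\rm in}|\le CL^{d/2}|x|^{-d-\delta}$, and
\begin{equation}\label{eq:err}
\E[\EE_L]=O(L^{d/2-\delta}).
\end{equation}
We say that \emph{condition} (B) holds at $b$ if there is a constant $C$ such that, for all large $L$, all boxes $\Lambda\supset\Lambda_{4L}$ and all $\eps\in(0,1]$,
\begin{equation}\tag{B}
\big|\,\E[D_{\Lambda,\eps}\,|\,W|_{\Lambda_L}]-\E D_{\Lambda,\eps}\,\big|\le C\big(L^{d/2}+\eps L^d+\EE_L\big).
\end{equation}

\subsection{Interface and spin-wave bounds}

\begin{lemma}\label{lem:cut}
If $d\le2$, then \textup{(B)} holds at every $b$.
\end{lemma}
\begin{proof}
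Let $L\ge2r$. Delete from $H_\Lambda$ the terms for which $x+\Lambda_r$ meets both $\Lambda_{2L}$ and its complement. These sites $x$ form a set $J$ of size $O(L^{d-1})$, contained in $\{|x|>3L/2\}$. The deletion changes $F_\Lambda$ by at most $C\sum_{x\in J}(1+|h_x|)$, and replaces it by $F_{\Lambda_{2L}}+F_{\Lambda\setminus\Lambda_{2L}}$.

The first summand contributes at most $C\eps L^d$ to $D_{\Lambda,\eps}$. In the second, replacing $h$ by $h^{\rm out}$ costs at most $C\EE_L$. There is thus a variable $D'$, independent of $W|_{\Lambda_L}$, such that
\[|D_{\Lambda,\eps}-D'|\le C\Big(\eps L^d+\EE_L+\sum_{x\in J}(1+|h_x^{\rm out}|)\Big).\]
Take conditional and unconditional expectations, and use \eqref{eq:err} together with $d-1\le d/2$.
\end{proof}

The next proof uses the two opposite spin waves of \cite{Pfi81,AW90}. Rotating $h$ by a varying angle would change its law, so we rotate the underlying noise $W$ instead.

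\begin{lemma}\label{lem:wave}
In the setting of Theorem \ref{thm:on}, \textup{(B)} holds at $b=0$.
\end{lemma}
\begin{proof}
Let $R_\alpha$ be the rotation by the angle $\alpha$ in the plane of the first two coordinates, and let $P$ be the orthogonal projection onto this plane. Then
\begin{equation}\label{eq:rot}
\tfrac12(R_\alpha+R_{-\alpha})=\mathrm{Id}-(1-\cos\alpha)P.
\end{equation}
Choose a $(\pi/L)$-Lipschitz function $\alpha:\Z^d\to[0,\pi]$ equal to $\pi$ on $\Lambda_{2L}$ and to $0$ outside $\Lambda_{3L}$. Put $W_y^\pm=R_{\pm\alpha_y}W_y$ and $h^\pm=g*W^\pm$.

In the integral defining $F_\Lambda(h^\pm,\eps e_1)$, substitute $R_{\pm\alpha_x}\sigma_x$ for $\sigma_x$. By the Cauchy--Schwarz inequality, or by subadditivity of the supremum if $T=0$, the average of the two free energies is at least the free energy of the averaged Hamiltonian. Computing this Hamiltonian with \eqref{eq:rot}, we obtain
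\begin{equation}\label{eq:sw}
\tfrac12\big(F_\Lambda(h^+,\eps e_1)+F_\Lambda(h^-,\eps e_1)\big)\ge F_\Lambda(h,\eps e_1)-CL^{d-2}-C\eps L^d-\sum_x|u_x|,
\end{equation}
where
\[u_x=\sum_yg(x-y)\big(1-\cos(\alpha_y-\alpha_x)\big)W_y.\]

Split $u_x=u_x^{\rm in}+u_x^{\rm out}$ according to whether $y\in\Lambda_L$. The term $u_x^{\rm in}=(1+\cos\alpha_x)h_x^{\rm in}$ vanishes on $\Lambda_{2L}$, so $\sum_x|u_x^{\rm in}|\le2\EE_L$. For every $x$, since $d\le4$,
\[\E|u_x^{\rm out}|^2\le C\sum_zg(z)^2\min\big(1,|z|/L\big)^4\le CL^{-d}\sum_zg(z)^2|z|^d\le CL^{-d}.\]
For $x\notin\Lambda_{4L}$, only the sites $y\in\Lambda_{3L}$ contribute, and $\E|u_x^{\rm out}|\le CL^{d/2}|x|^{-d-\delta}$. Together these bounds give $\sum_x\E|u_x^{\rm out}|\le CL^{d/2}$.

Let $\Phi(w)=\E[F_\Lambda(h,\eps e_1)\,|\,W|_{\Lambda_L}=w]$. Given $W|_{\Lambda_L}=w$, both $W^+$ and $W^-$ have the law of $W$ given $W|_{\Lambda_L}=R_\pi w$. Taking conditional expectations in \eqref{eq:sw} and using $d-2\le d/2$, we get
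\[\Phi(w)-\Phi(R_\pi w)\le C\big(L^{d/2}+\eps L^d+\EE_L(w)\big).\]
By invariance under the global rotation $R_\pi$, the left-hand side equals $\E[D_{\Lambda,\eps}\,|\,W|_{\Lambda_L}=w]$. It changes sign under $w\mapsto R_\pi w$, whereas $\EE_L$ is unchanged. Hence $\E D_{\Lambda,\eps}=0$, and the bound holds in absolute value.
\end{proof}

\subsection{A covariant order parameter}

Let $B_t$ be the event that $(g*W)_0^1\in[t,t+1]$ and that all the other coordinates $(g*W)_x^i$ with $x\in\Lambda_{2r}$ lie in $[-1,1]$. By Lemma \ref{lem:ac}(ii), it has positive probability. On this event, the field at the origin is strong enough to fix the local order parameter in every phase.

\begin{lemma}\label{lem:sat}
There is a function $\eta(t)$, tending to $0$ as $t\to\infty$, such that for all boxes $\Lambda$ and all $\eps\in(0,1]$,
\[\Big|\E\Big[\frac{\partial D_{\Lambda,\eps}}{\partial h_0^1}\,\Big|\,W\Big]\Big|\le\eta(t)\quad\text{a.s.\ on }B_t.\]
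\end{lemma}
\begin{proof}
We may assume that $\Lambda\supset\Lambda_r$, since otherwise the derivative is zero. Let $F(s)$ be one of the two free energies in $D_{\Lambda,\eps}$, viewed as a function of the total coefficient $s$ of $f_0^1$. Let $f^*$ be the essential supremum of $f^1$, and let $\ell(s)=T\log\int e^{sf^1/T}\dd\kappa^{\otimes\Lambda_r}$. Then $\ell(0)=0$, and $\ell(s)/s\to f^*$ as $s\to\infty$.

On $B_t$, the other terms of the Hamiltonian that involve spins in $\Lambda_r$ have total size at most $K=C(1+\sum_{x\in\Lambda_{2r}}|\zeta_x|)$. Deleting them factorizes the integral, so $F(s)-F(0)\ge\ell(s)-2K$ for $s>0$. By convexity,
\[f^*\ge F'(s)\ge\frac{\ell(s)-2K}{s}.\]
On $B_t$ the actual coefficient is $s=t+\zeta_0^1+O(1)$. For fixed $\zeta$, both derivatives therefore tend to $f^*$ as $t\to\infty$, uniformly in $\Lambda$, $\eps$ and $W\in B_t$. They are bounded, and $\zeta$ is independent of $W$, so dominated convergence concludes the proof.
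\end{proof}

Let $\Delta\ge0$ be the difference between the right and left derivatives of $t\mapsto p(b+te_1)$ at $0$. The following construction is a simplified form of the covariant states of \cite{AW90}.

\begin{lemma}\label{lem:cov}
Assume that \textup{(B)} holds at $b$. There is a bounded covariant field $m$, which is a function of $W$ alone, with the following properties.
\begin{enumerate}
\item[(i)] $\E m_0^1\ge\Delta$.
\item[(ii)] $|m_0^1|\le\eta(t)$ a.s.\ on $B_t$.
\item[(iii)] For large $L$, there are centered functions $G_L$ of $W|_{\Lambda_L}$ that satisfy \eqref{eq:grad} with $M=\check g*m$, and such that $|G_L|\le C(L^{d/2}+\EE_L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $p_N(t)=|\Lambda_N|^{-1}\E F_{\Lambda_N}(h,b+te_1)$ are convex and differentiable, and they converge to $p(b+te_1)$. Hence $\liminf_N(p_N'(\eps)-p_N'(-\eps))\ge\Delta$ for each $\eps>0$. The same inequality then holds along some sequence $\eps_N\to0$. Define
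\[D^N=\frac1{|\Lambda_N|}\sum_{v\in\Lambda_N}D_{\Lambda_N-v,\,\eps_N},\qquad m_x^N=\E[\nabla_{h_x}D^N\,|\,W].\]
Then $|m_x^N|\le2\|f\|_\infty$. The averaging over $v$ gives $|m_x^N-m_0^N\circ\theta_x|\le C|x|/N$. By stationarity, the first component of $\E m_0^N$ equals $p_N'(\eps_N)-p_N'(-\eps_N)$.

Pass to a subsequence along which $m_0^N$ converges weakly in $L^2$ to some $m_0$. Then $m_x^N$ converges weakly to $m_x=m_0\circ\theta_x$ for every $x$. Property (i) follows, and (ii) follows from Lemma \ref{lem:sat}.

For (iii), let $G_L^N=\E[D^N\,|\,W|_{\Lambda_L}]-\E D^N$. For $y\in\Lambda_L$,
\[\partial_yG_L^N=\E\big[(\check g*m^N)_y\,\big|\,W|_{\Lambda_L}\big].\]
Since $g\in\ell^1$, for fixed $L$ the $G_L^N$ are centered, uniformly Lipschitz functions of finitely many variables. Along a further subsequence they converge locally uniformly, for every $L$, to centered Lipschitz functions $G_L$ with
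\[\partial_yG_L=\one_{\Lambda_L}(y)\,\E\big[M_y\,\big|\,W|_{\Lambda_L}\big].\]
If $y+\Lambda_R\subset\Lambda_L$, this differs from $M_y$ in $L^2$ by at most $\|M_0-\E[M_0\,|\,W|_{\Lambda_R}]\|_{L^2}$. That quantity tends to $0$ as $R\to\infty$, by martingale convergence, which proves \eqref{eq:grad}.

Finally, (B) applies to all the boxes $\Lambda_N-v$ except a proportion $O(L/N)$. Each of the remaining terms of $G_L^N$ is at most $C\sum_{y\in\Lambda_L}(1+|W_y|)$, by the Lipschitz bound. Letting $N\to\infty$ with $L$ fixed gives the bound on $|G_L|$.
\end{proof}

\section{Proofs of the main theorems}
\subsection{Proofs of the two general criteria}

\subsubsection{Proof of Theorem \ref{thm:var}}
Let $\Gamma_L=\sum_y\partial_yX_L\cdot\RR\,\partial_yX_L$ and $U_y=M_y\cdot\RR M_y=U_0\circ\theta_y$. Since $\RR$ is a contraction, \eqref{eq:grad} and the Cauchy--Schwarz inequality give
\[\Gamma_L-\frac1{|\Lambda_L|}\sum_{y\in\Lambda_L}U_y\longrightarrow0\quad\text{in }L^1.\]
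By the ergodic theorem, $\Gamma_L$ converges in $L^1$ to a variable $\Gamma$ with
\[\E\Gamma=\E U_0=\sum_{q\ge0}\frac{\E|\pi_qM_0|^2}{q+1}.\]

The limit $\Gamma$ is a function of $\zeta$. Indeed, $U_0$ can be approximated in $L^1$ by a bounded function of $\zeta$ and of finitely many $W_y$. The spatial average of such a function has conditional variance $O(L^{-d})$ given $\zeta$.

Taking $\varphi(x)=x$ in \eqref{eq:ibp} gives $\E[X_L^2|\zeta]=\E[\Gamma_L|\zeta]$. Thus $\Gamma\ge0$ and $\E[X_L^2]\to\E\Gamma$. We set $s=\sqrt\Gamma$. Next, let $\psi_L(t)=\E[e^{itX_L}|\zeta]$. Taking $\varphi(x)=e^{itx}$ in \eqref{eq:ibp} gives
\[\psi_L'(t)+t\,\Gamma\,\psi_L(t)=-t\,\E\big[(\Gamma_L-\Gamma)e^{itX_L}\,\big|\,\zeta\big].\]
Solving this equation with $\psi_L(0)=1$, we obtain
\[\E\big|\psi_L(t)-e^{-\Gamma t^2/2}\big|\le t^2\,\E|\Gamma_L-\Gamma|\longrightarrow0.\]
Hence $X_L$ converges in law to $sZ$.

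If $\Pp(|X_L|>C)\to0$, then $|sZ|\le C$ a.s., which forces $s=0$. Every $\pi_qM_0$ then vanishes, and so does $M_0$.\qed

\subsubsection{Proof of Theorem \ref{thm:ent}}
The absolutely continuous part of $\rho_\tau$ vanishes on $A$. By \eqref{eq:hl}, $\tau_0$ lies in the closed linear span of $(\tau_x)_{x\prec0}$, so it is measurable with respect to these variables. Write $\mathsf H$ for Shannon entropy and $\mathsf I$ for mutual information. Since $\tau_0$ takes finitely many values, martingale convergence gives
\[\eta_R:=\mathsf H\big(\tau_0\,\big|\,\tau_x:\ x\prec0,\ x\in\Lambda_R\big)\longrightarrow0\quad\text{as }R\to\infty.\]
The chain rule in lexicographic order gives $\mathsf H(\tau|_{\Lambda_L})\le\eta_R|\Lambda_L|+O_R(L)$. Hence $\mathsf H(\tau|_{\Lambda_L})=o(L^2)$.

Now fix $R$, and place in $\Lambda_L$ disjoint translates $v_1+\Lambda_R,\dots,v_K+\Lambda_R$, with $K\sim|\Lambda_L|/|\Lambda_R|$. The restrictions of $W$ to these blocks are independent, and mutual information is superadditive over independent variables. By stationarity,
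\[K\,\mathsf I\big(\tau_0;W|_{\Lambda_R}\big)\le\sum_{i=1}^K\mathsf I\big(\tau|_{\Lambda_L};W|_{v_i+\Lambda_R}\big)\le\mathsf I\big(\tau|_{\Lambda_L};W|_{\Lambda_L}\big)\le\mathsf H(\tau|_{\Lambda_L}).\]
Letting $L\to\infty$ shows that $\tau_0$ is independent of $W|_{\Lambda_R}$, for every $R$.\qed

\subsection{Proofs of the rounding theorems}

\subsubsection{Proof of Theorem \ref{thm:ising}}
We use the notation of Section \ref{sec:filter}.

\medskip\noindent\underline{$\bullet$ All chaoses cancel.}
Let $M_y=\E[\phi_y^+-\phi_y^-\,|\,\FF]$. By \eqref{eq:dF}, Lemma \ref{lem:loc} and Jensen's inequality, $G_L=F^+_{\Lambda_L}-F^-_{\Lambda_L}$ satisfies \eqref{eq:grad}. Changing the boundary condition affects only $4(2L+1)$ edges, so $|G_L|\le8|\Lambda_L|^{1/2}$ for every field. Thus $|X_L|\le16$, and Theorem \ref{thm:var} gives $M=0$. By \eqref{eq:grad},
\[\sum_y\E|\partial_yG_L|^2=o(L^2).\]

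\medskip\noindent\underline{$\bullet$ A coupling with equal filtered fields.}
If $T=0$, then $\sigma^\pm$ and $\phi^\pm$ are $\FF$-measurable, and $M=0$ says that $\phi^+=\phi^-$.

If $T>0$, Lemma \ref{lem:law} shows that $(W,\zeta,\phi^+)$ and $(W,\zeta,\phi^-)$ have the same law. Sample $(W,\zeta,\phi)$ from this law. Then sample $\sigma^+$ and $\sigma^-$ independently, each from its conditional law given $(W,\zeta)$ and $\phi^\pm=\phi$. The conditional laws of a stationary law are covariant, so the resulting joint law is stationary.

In both cases we obtain a stationary family $(W,\zeta,\sigma^+,\sigma^-)$ in which $\sigma^\pm$ has conditional law $\nu^\pm$ given $\FF$. Moreover, $g_j*\sigma^+$ and $g_j*\sigma^-$ have the same limit in $L^2$. Let $\tau=\sigma^+-\sigma^-$. Since $\rho_\tau\le2\rho$, we have $\hat g_j\to\lambda\one_A$ in $L^2(\rho_\tau)$, and therefore
\[\lambda^2\rho_\tau(A)=\lim_{j\to\infty}\E\big|(g_j*\tau)_0\big|^2=0.\]

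\medskip\noindent\underline{$\bullet$ Conclusion.}
The field $\tau$ takes values in $\{-2,0,2\}$. By Theorem \ref{thm:ent}, $\tau_0$ is independent of $W$.

On the other hand, a strong field fixes the spin in every Gibbs state. If $b+h_0>4$, then $\nu^\pm(\sigma_0=-1)\le e^{-2(b+h_0-4)/T}$, where the bound is read as $0$ for $T=0$. Hence $\Pp(\tau_0\ne0\,|\,\FF)\le\omega(h_0)$, for a bounded function $\omega$ that tends to $0$ at $+\infty$. Conditioning on an event of positive probability that depends only on $W$, we get
\[\Pp(\tau_0\ne0)=\Pp\big(\tau_0\ne0\,\big|\,(g*W)_0>t\big)\le\E\big[\omega\big((g*W)_0+\zeta_0\big)\,\big|\,(g*W)_0>t\big].\]
Since $\zeta$ is independent of $W$, the right-hand side tends to $0$ as $t\to\infty$. Thus $\sigma^+=\sigma^-$ a.s., so $\nu^+=\nu^-$ a.s., and the Gibbs state is unique.\qed

\subsubsection{Proof of Theorems \ref{thm:gen} and \ref{thm:on}}
We first put Theorem \ref{thm:gen} in the setting of Section \ref{sec:free}. Let $S_0\le S$ be continuous and positive almost everywhere. Since $S$ is even, we may take $S_0$ even. Cover the open set $\{S_0>0\}$ by countably many balls whose closures it contains. Add up smooth bump functions on these balls with small enough positive weights, and symmetrize. This produces a smooth even function $\hat g$ with $0\le\hat g\le\sqrt{S_0}$ that is positive almost everywhere. The kernel $g$ is real and satisfies \eqref{eq:decay}, and \eqref{eq:dec} holds. For Theorem \ref{thm:on}, the kernel is given and $\zeta=0$.

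By Lemma \ref{lem:cut} in the first case and Lemma \ref{lem:wave} in the second, condition (B) holds at the point $b$ under consideration. Let $m$ and $G_L$ be given by Lemma \ref{lem:cov}. By \eqref{eq:err} and Markov's inequality, $\Pp(|G_L|>C'L^{d/2})\to0$ for some constant $C'$. Theorem \ref{thm:var} then gives $\check g*m=0$, and consequently
\[\int|\hat g|^2\dd\rho_{m-\E m_0}=0.\]
The measure in this integral is absolutely continuous by Lemma \ref{lem:ac}(i), and $\hat g\ne0$ almost everywhere. The measure is therefore zero, which means that $m_0$ is deterministic.

Since $\Pp(B_t)>0$, properties (i) and (ii) of Lemma \ref{lem:cov} give $\Delta\le m_0^1\le\eta(t)$ for every $t$. Hence $\Delta=0$. The same argument applies in each coordinate direction, and a convex function whose partial derivatives all exist at a point is differentiable there. For the $O(n)$ model, $p$ is rotation invariant, so its gradient at $0$ vanishes.\qed

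\end{document}
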